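\documentclass[11pt,twoside]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in,a4paper]{geometry}

\newtheorem{thm}{Theorem}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\R{\mathbb R}
\def\A{\mathbb A}\def\F{\mathbb F}\def\T{\mathbb T}
\def\cO{\mathcal O}\def\cF{\mathcal F}\def\cL{\mathcal L}
\def\cE{\mathcal E}\def\cV{\mathcal V}\def\cN{\mathcal N}
\def\m{\mathfrak m}\def\n{\mathfrak n}\def\p{\mathfrak p}
\def\Zb{\overline{\Z}_p}\def\rb{\bar\rho}
\def\Ad{\mathrm{Ad}}\def\ad{\mathrm{ad}^0}\def\Sel{\mathrm{Sel}}
\def\len{\mathrm{len}}\def\Gal{\mathrm{Gal}}\def\Fr{\mathrm{Frob}}
\def\tr{\mathrm{tr}}\def\SL{\mathrm{SL}}\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}\def\Hom{\mathrm{Hom}}\def\Nm{\mathrm N}
\def\ur{\mathrm{ur}}\def\ram{\mathrm{ram}}
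\def\sa{\mathsf a}\def\ssl{\mathsf s}\def\se{\mathsf e}

\title[Twisted adjoint $L$-values and abelian base change]
{Twisted adjoint $L$-values and congruences for the base change of a
modular form to a real abelian field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{\bf Introduction}

In 1998 Doi, Hida and Ishii \cite{DHI} proposed a meaning for the values at
$s=1$ of the adjoint $L$-function of a newform $f$, twisted by the nontrivial
characters of a real cyclic field $F$. The primes dividing these values should
be those modulo which the base change $f_F$ is congruent to a Hilbert eigenform
that is not a base change. The model is Hida's theorem \cite{Hi81} on the
untwisted value, which was extended to Hilbert modular forms by Ghate \cite{Gh}
and Dimitrov \cite{Di05}, and to $\GL(n)$ by Balasubramanyam and Raghuram
\cite{BR}. These extensions normalize the $L$-value by the periods of $f_F$.
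The difficulty is to compare those periods with the periods of $f$ up to
$p$-adic units; see \cite{Hi99} and \cite[\S\,4.1]{TU}. This is closely tied
to the Bloch--Kato conjecture for the adjoint motive of $f$ over $F$, which for
$F=\Q$ is a theorem of Diamond, Flach and Guo \cite{DFG}.
Tilouine and Urban \cite{TU} solved the problem for quadratic $F$; see also
\cite[\S\,4.7]{TU} on fields of $2$-power degree, and Lv--Xie \cite{LX} on
quadratic extensions of a totally real field. The argument of \cite{TU} uses a
cycle on a Hilbert modular surface and the non-vanishing of self-dual
$L$-values, and neither is available for a cubic field. For characters of
higher order, Loeffler and Zerbes \cite{LZ} bounded Selmer groups from above at
ordinary primes, under restrictive hypotheses. As far as we know, no field of
odd degree greater than one has been treated.
Here we prove the Bloch--Kato formula and the congruence criterion for every
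real abelian field, at ordinary and non-ordinary primes alike, under the
conditions (H1)--(H3) below.

\medskip

Let $f\in S_k(\Gamma_0(N))$ be a newform of even weight $k\geq2$. Let $F$ be a
real abelian field of degree $d$ and discriminant $D_F$. Put $G=\Gal(F/\Q)$,
and let $\Psi$ be its group of characters, viewed as primitive Dirichlet
characters. Fix a prime $p$ and an isomorphism $\C\simeq\overline\Q_p$. Let $v$
be the valuation with $v(p)=1$, and write $x\sim y$ if $v(x)=v(y)$.
Let $\rb:G_\Q\to\GL_2(\kappa_0)$ be the residual representation of $f$, where
$\kappa_0$ is the field generated by its traces. Let $\Sigma_0$ be the set of
primes other than $p$ at which $\rb$ ramifies. We assume throughout:
\begin{itemize}
\item[(H1)] $p\geq7$, $p>k$, and $p\nmid NdD_F(4^{f_2}-1)$, where $f_2$ is the
residue degree of $2$ in $F$;
\item[(H2)] the image of $\rb$ contains $\SL_2(\kappa_0)$;
\item[(H3)] $H^0(F_w,\ad\rb(1))=0$ for every place $w$ of $F$ above $\Sigma_0$.
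\end{itemize}
Condition (H3) is empty if $N=1$. For squarefree $N$ it says that
$p\nmid\Nm w^2-1$ at these places.

Let $\cO$ be the ring of integers of a sufficiently large finite extension of
$\Q_p$. For a finite $\cO$-module $X$, let $\len\,X$ be the valuation of its
Fitting ideal. Put $A_f=\ad\rho_f\otimes\Q_p/\Z_p$. Let
$\Sel_\Sigma(F,A_f)\subset H^1(F,A_f)$ consist of the classes that satisfy the
Bloch--Kato condition above $p$ and are unramified outside $\Sigma\cup\{p\}$.
Let $\Omega^\pm(f)$ be the canonical periods of $f$ (\S\,\ref{sec:coh}).
Our first result is proved in \S\,\ref{sec:proof1}.

\begin{thm}\label{thm:BK}
Let $\Sigma$ be a finite set of primes that contains those dividing $N$ and
does not contain $p$. Then $\Sel_\Sigma(F,A_f)$ is finite, and
$$
\len\,\Sel_\Sigma(F,A_f)\ =\ v\Big(\prod_{\psi\in\Psi}
\frac{L^\Sigma(1,\Ad f\otimes\psi)}{\pi^{k+1}\,\Omega^+(f)\,\Omega^-(f)}\Big),
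$$
where $L^\Sigma$ omits the Euler factors at $\Sigma$ and at infinity.
If $\rb$ ramifies at every prime dividing $N$, the same formula holds for
$H^1_f(F,A_f)$ and the Euler products over all finite primes.
\end{thm}

This is the $p$-part of the Bloch--Kato formula for the adjoint motive of $f$
over $F$, in the form proved in \cite{DFG} for $d=1$ and in \cite{TU} for
$d=2$. Its automorphic consequences are derived in \S\,\ref{sec:proof2}. Let
$\Omega^\pm(f_F)$ be the canonical periods of $f_F$ for the signs
$\pm(1,\dots,1)$.

\begin{thm}\label{thm:DHI}
Suppose that $\rb$ ramifies at every prime dividing $N$.
\begin{enumerate}
\item We have $\Omega^+(f_F)\sim\Omega^+(f)^d$ and
$\Omega^-(f_F)\sim\Omega^-(f)^d$.
\item The number
$\prod_{\psi\neq1}L(1,\Ad f\otimes\psi)/(\pi^{k+1}\Omega^+(f)\Omega^-(f))$
is $p$-integral. It is a non-unit if and only if $f_F$ is congruent to a
Hilbert newform of parallel weight $k$ and trivial character, unramified
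outside $N$, that is not fixed by $G$. For cyclic $F$, not being fixed by $G$
means not being a base change from $\Q$.
\end{enumerate}
\end{thm}

The proof runs as follows. Pairing two modular symbols on a Hilbert modular
variety by Poincar\'e duality gives an integral linear form on the Hecke
algebra. Its coefficients are products of standard $L$-values divided by
adjoint $L$-values. We prove a simultaneous non-vanishing result modulo $p$
(Prop.\,\ref{prop:nv}) that makes the numerators units at base changes. Hence
the adjoint $L$-value divides the congruence number. We prove the opposite
divisibility for just one auxiliary newform $f_0\equiv f$, which has no
congruences among the forms that are new at a suitable set of primes. This
forces the linear form to generate the dual of the Hecke algebra, and the
formula for $f$ follows. The use of an isolated newform together with Wiles's
numerical criterion goes back to Khare \cite{Kh}. That non-vanishing modulo $p$
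yields one divisibility is also the basis of one half of \cite{TU}.

We do not separate the individual characters $\psi$ in Thm.\,\ref{thm:BK},
although varying $F$ isolates each Galois orbit of characters. We also do not
treat the periods of $f_F$ with mixed signs.

\bigskip
\section{\bf Periods, Hecke algebras and Selmer groups}

In this section $K$ is $\Q$ or $F$, and $d_K=[K:\Q]$. A newform over $K$ always
has parallel weight $k$ and trivial central character. We enlarge $\cO$ finitely
many times without comment, and $\varpi$ is its uniformizer. The Galois
representation $\rho_g$ of a newform $g$ of level prime to $p$ is compatible
with the local Langlands correspondence away from $p$ \cite{Ca,Ta89}, and is
crystalline with weights $0,k-1$ above $p$ \cite{Br,Ki}. By (H2),
$\rb(G_{\Q^{\rm ab}})=\SL_2(\kappa_0)$. So the value of $\tr\,\rb(\Fr_r)$ can
be prescribed together with any congruence condition on the prime $r$.

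\subsection{Depleted forms and the Petersson product}

The letter $S$ always denotes a finite set of primes with $\Sigma_0\subset S$
and $p\notin S$. We write $w\in S$ for the places of $K$ above $S$. Let
$\cF_K(S)$ be the set of newforms $g$ over $K$ that are unramified outside $S$
and satisfy $\rb_g\simeq\rb|_{G_K}$. For such a $g$ put
$\Lambda^S(g)=\pi^{-(k+1)d_K}L^S(1,\Ad g)$, which is nonzero. For
$g\in\cF_\Q(S)$ put $\Lambda^S(g,\psi)=\pi^{-k-1}L^S(1,\Ad g\otimes\psi)$.
Then $g_F\in\cF_F(S)$, and
\begin{equation}\label{eq:factor}
\Lambda^S(g_F)=\prod_{\psi\in\Psi}\Lambda^S(g,\psi).
\end{equation}

Let $g^S$ be obtained from $g$ by deleting the Fourier coefficients at ideals
not prime to $S$. Put $\n_S=\prod_{w\in S}w^{2+\mathrm{Sw}_w(\rb)}$, where
$\mathrm{Sw}$ is the Swan conductor. For an ideal $\n$ prime to $p$, let
$$
Y(\n)=\PGL_2(K)\backslash\PGL_2(\A_K)/\mathrm{PSO}(2)^{d_K}K_0(\n),
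$$
and let $W$ be its Atkin--Lehner involution. The Petersson product
$\langle\ ,\ \rangle$ is the integral over $Y(\n)$ for the hyperbolic measure,
not divided by the volume. At level $\n_S$, let $\m_S$ be the ideal generated
by $\varpi$, the operators $T_w-\tr\,\rb(\Fr_w)$ for $w\notin S\cup\{p\}$, and
the operators $U_w$ for $w\in S$.

\begin{lemma}\label{lem:dep}
The forms $g^S$, for $g\in\cF_K(S)$, are a basis of the $\m_S$-part of the
space of cusp forms of level $\n_S$. There is a $p$-adic unit $u$, independent
of $g$, such that
$$
\langle g^S|W,g^S\rangle=u\,\epsilon_S(g)\,\Lambda^S(g),\qquad
\epsilon_S(g)=\prod_{w\in S}\epsilon_w(g).
$$
Here $\epsilon_w(g)=\Nm w^{-1}$ if $w^2$ does not divide the conductor of $g$,
and otherwise $\epsilon_w(g)$ is the Atkin--Lehner sign of $g$ at $w$.
\end{lemma}

\begin{proof}
For $w\in S$, let $c_w$ be the conductor exponent of $g$ and $\delta_w$ the
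degree of its Euler factor. Then
$c_w+\delta_w=2+\mathrm{Sw}_w(\rho_g)=2+\mathrm{Sw}_w(\rb)$. So the local space
of oldforms at level $\n_S$ has dimension $\delta_w+1$. The eigenvalues of
$U_w$ on it are $0$ and the $\delta_w$ inverse roots of the Euler factor. The
latter are $p$-adic units, which proves the first assertion.

Let $\phi$ be a form of level $\n_S$ in the representation generated by $g$,
with first Fourier coefficient $a(1,\phi)$. The Rankin--Selberg series of
$\phi$ and $g^S$ involves only ideals prime to $S$. Its residue
\cite[\S\,4]{Sh78} gives
$\langle\phi,g^S\rangle=u\,a(1,\phi)\Lambda^S(g)$, where $u$ is $(k-1)!^{d_K}$
times powers of $2$, $\Nm\n_S$ and $D_K^{1/2}$.

It remains to compute $a(1,g^S|W)$, which is a local question. Let $B$ be the
unitary operator that raises the level by $w$. Let $\eta$ be the Atkin--Lehner
sign, and put $\lambda=a(w,g)\Nm w^{-k/2}$. Depletion at $w$ is given by
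$1-\lambda B+\Nm w^{-1}B^2$, by $1-\lambda B$, or by $1$, according as
$\delta_w=2,1,0$. The involution at $w$ sends $B^ig$ to
$\eta B^{\delta_w-i}g$, and $a(1,B^ig)=0$ for $i>0$. The local factor is thus
$\Nm w^{-1}$, $-\lambda\eta$ or $\eta$. In the middle case
$\lambda=-\eta\Nm w^{-1}$.
\end{proof}

Let $\T_K(S)\subset\prod_{g\in\cF_K(S)}\cO$ be the $\cO$-algebra generated by
the $T_w$ with $w\notin S\cup\{p\}$. It is finite, flat and reduced, and it is
local if $\cF_K(S)$ is not empty. Write $\lambda_g$ for the projection to the
factor $g$.

\subsection{Cohomology and modular symbols}\label{sec:coh}

We recall two standard formulas, at $p$-integral level.

\subsubsection{\bf The Poincar\'e pairing}
The stabilizers of the orbifold $Y(\n)$ have order prime to $p$, because
$p\geq5$ is unramified in $K$. Let $\cV$ be the local system attached to the
tensor product, over the real places, of
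$(\mathrm{Sym}^{k-2}\otimes\det^{1-k/2})(\cO^2)$. It is self-dual since $p>k$.

Let $g\in\cF_K(S)$. We take either $(\phi,\n,\m)=(g^S,\n_S,\m_S)$, or else
$\phi=g$, with $\n$ its conductor and $\m$ defined without the $U_w$. The
eigensystems in the boundary cohomology are reducible, and $\rb|_{G_K}$ is
absolutely irreducible. Hence $H^{d_K}_c(Y(\n),\cV)_\m=H^{d_K}(Y(\n),\cV)_\m$.
Let $H$ be this module modulo torsion. By Poincar\'e duality,
$[x,y]=\int x\cup Wy$ is a perfect pairing on $H$. All Hecke operators are
self-adjoint for it.

The space $H\otimes\C$ is a sum of copies of the $\m$-part of the cusp forms,
indexed by $\varepsilon\in\{\pm1\}^{d_K}$. Let $\omega^\varepsilon(\phi)$ be
the $\varepsilon$-component of the class of
$\phi(z)\prod_\tau(X_\tau-z_\tau Y_\tau)^{k-2}dz_\tau$. The period
$\Omega^\varepsilon(\phi)$ is defined, up to a unit, by requiring
$\omega^\varepsilon(\phi)/\Omega^\varepsilon(\phi)$ to be a primitive element
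of $H$. The $\varepsilon$-component pairs only with the
$(-\varepsilon)$-component, and
\begin{equation}\label{eq:cup}
[\omega^\varepsilon(\phi),\omega^{-\varepsilon}(\phi)]\ \sim\
\langle\phi|W,\phi\rangle .
\end{equation}
See \cite{Gh} and \cite[\S\,4]{Di05}, and \cite[\S\,3.3]{BR} for the general
mechanism.

\subsubsection{\bf Modular symbols}
Let $\chi$ be a Hecke character of $K$ of finite order, with conductor
$\mathfrak c$ prime to $p$ and signature $\varepsilon$. Put
$L(s,\phi\otimes\chi)=\sum\chi(\mathfrak a)a(\mathfrak a,\phi)\Nm\mathfrak a^{-s}$.
There is a linear form $\ell_\chi:H\to\cO$, independent of $\phi$, that vanishes
on all sign components but one. We label the signs so that this component is
$\varepsilon$. Then
\begin{equation}\label{eq:symbol}
\ell_\chi(\omega^\varepsilon(\phi))\ \sim\ \pi^{-d_K}L(1,\phi\otimes\chi).
\end{equation}
See \cite{Hi94} or \cite{Di13}. To define $\ell_\chi$, one pulls back along the
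proper map
$$
K^\times\backslash\A_K^\times/U(\mathfrak c)\to Y(\n),\qquad
y\mapsto\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)
\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right).
$$
Here $U(\mathfrak c)$ is the group of unit finite id\`eles congruent to $1$
modulo $\mathfrak c$, and $x$ generates $\mathfrak c^{-1}$ at the places
dividing $\mathfrak c$ and is zero elsewhere. One then projects $\cV$ to the
extreme weight corresponding to $s=1$, integrates over each component, and sums
against $\chi$. Each step is $p$-integral. Unfolding gives the $L$-value times a
Gauss sum, which is a unit.

\subsection{A linear form on the Hecke algebra}

\begin{proposition}\label{prop:h}
Let $\chi_\pm$ be Hecke characters of $F$ as above, with signatures
$\pm(1,\dots,1)$. There is $h\in\Hom_\cO(\T_F(S),\cO)$ such that
$$
h=\sum_{g\in\cF_F(S)}J(g)\lambda_g,\qquad
J(g)\sim\frac{L(1,g^S\otimes\chi_+)\,L(1,g^S\otimes\chi_-)}{\pi^{2d}\Lambda^S(g)}.
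$$
\end{proposition}

\begin{proof}
Work at level $\n_S$. By perfectness, $\ell_{\chi_-}=[\ \cdot\ ,y]$ for some
$y\in H$. The classes $\omega^\varepsilon(g^S)$ are a basis of $H\otimes\C$, and
different $g$ give orthogonal classes. Therefore
$$
y=\sum_g\frac{\ell_{\chi_-}(\omega^-(g^S))}{[\omega^-(g^S),\omega^+(g^S)]}\,
\omega^+(g^S).
$$
Put $h(t)=\ell_{\chi_+}(ty)$, and apply Lemma \ref{lem:dep}, (\ref{eq:cup}) and
(\ref{eq:symbol}).
\end{proof}

The numerators are controlled by the next result, whose proof is postponed to
\S\,\ref{sec:nv}.

\begin{proposition}\label{prop:nv}
Let $\varepsilon=\pm1$. There is a Dirichlet character $\chi$, of conductor an
arbitrarily large power of $3$ and with $\chi(-1)=\varepsilon$, such that
$$
L(1,g^S\otimes\chi\psi)\ \sim\ \pi\,\Omega^\varepsilon(g)
\qquad\text{for all $g\in\cF_\Q(S)$ and all $\psi\in\Psi$.}
$$
\end{proposition}

\subsection{Selmer groups}

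For $g\in\cF_\Q(S)$ put
$$
\ssl_K(S,g)=\len\,\Sel_S(K,A_g),\qquad
\sa_K(S,g)=v\Big(\frac{\Lambda^S(g_K)}{(\Omega^+(g)\Omega^-(g))^{d_K}}\Big).
$$
Since $p\nmid d$, we have
$\Sel_S(F,A_g)=\bigoplus_\psi\Sel_S(\Q,A_g\otimes\psi)$. We use the following
results over $\Q$.

\begin{theorem}[Diamond--Flach--Guo \cite{DFG}]\label{thm:DFG}
Let $g\in\cF_\Q(S)$.
\begin{enumerate}
\item[(a)] $\Omega^\pm(g^S)\sim\Omega^\pm(g)$.
\item[(b)] $\ssl_\Q(S,g)=\sa_\Q(S,g)$.
\item[(c)] Every lift of $\rb$ to $\cO$ that has determinant $\det\rho_f$, is
unramified outside $S\cup\{p\}$, and is crystalline with weights $0,k-1$ at $p$,
comes from a member of $\cF_\Q(S)$.
\end{enumerate}
\end{theorem}

Part (a) is their form of Ihara's lemma, and (b) and (c) are their
Thms.\,0.2 and 0.3. In (b) we have evaluated their congruence ideal, which is
generated by the pairing of the primitive classes attached to $g^S$, by means of
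(a), (\ref{eq:cup}) and Lemma \ref{lem:dep}.

\begin{lemma}\label{lem:change}
Let $g\in\cF_\Q(S)$ and $S\subset S'$. If $\ssl_F(S,g)$ is finite, then
$$
\ssl_F(S',g)-\ssl_F(S,g)=\sa_F(S',g)-\sa_F(S,g).
$$
\end{lemma}

\begin{proof}
For $w\in S'\setminus S$, the quotient $H^1(F_w,A_g)/H^1_{\ur}$ is isomorphic to
$H^0(F_w,A_g(-1))$, whose length is $-v(L_w(1,\Ad g_F))$. So it suffices to
show that $\Sel_{S'}(F,A_g)$ surjects onto the sum of these quotients. By
Poitou--Tate duality, the cokernel is dual to a quotient of the Selmer group in
$H^1(F,\ad\rho_g(1))$ that is dual to $\Sel_S(F,A_g)$. This group is torsion
free, as $H^0(F,\ad\rb(1))=0$. In the Greenberg--Wiles formula
\cite[\S\,2.3]{DDT} the terms at $p$ and at infinity cancel, and the terms at
$S$ are non-negative. So its rank is at most the corank of $\Sel_S(F,A_g)$,
which is zero.
\end{proof}

\bigskip
\section{\bf Integrality of twisted adjoint $L$-values}

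The goal of this section is the following statement over $\Q$.

\begin{proposition}\label{prop:trace}
For every $S$ and every nontrivial $\psi\in\Psi$,
$$
\sum_{g\in\cF_\Q(S)}\frac{\Lambda^S(g,\psi)}{\epsilon_S(g)\,\Lambda^S(g)}
\ \in\ \Zb .
$$
\end{proposition}

We use Shimura's integral \cite{Sh75}, as Sturm \cite{St} and Hida \cite{Hi90}
did. Let $c$ be the conductor of $\psi$, and let $N_S$ be the positive generator
of $\n_S$. Let $M$ be a perfect square that is divisible by $4c^2N_S$ and has
the same prime factors. Put $e(z)=\exp(2\pi iz)$ and $\nu=k/2-1$. In this
section $u$ denotes various $p$-adic units that do not depend on $g$.

\subsection{An Eisenstein series of weight $3/2$}

Let $j(\gamma,z)$ be the theta multiplier. Put
$$
\theta(z)=\sum_{n\geq1}\psi(n)e(n^2z),\qquad
E(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(M)}
\psi(d_\gamma)\,j(\gamma,z)^{-3}\,\mathrm{Im}(\gamma z)^s .
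$$
Then $\theta E$ has weight $2$ and trivial character on $\Gamma_0(M)$. The form
$\theta|W_M=u\sum_n\bar\psi(n)e(Mn^2z/4c^2)$ has coefficients in $\Zb$, and they
are supported on the squares.

By \cite[Prop.\,1]{Sh75}, the $n$-th Fourier coefficient of
$L_M(4s+2,\psi^2)\,E|W_M$ is
$$
u\,M^{-s}\alpha(n,s)\,\xi(n,y,s),\qquad
\xi(n,y,s)=y^s\int_\R e(-nx)\,z^{-3/2}|z|^{-2s}dx .
$$
Here $L_M$ omits the Euler factors at $M$. We have
$\alpha(0,s)=L_M(4s+1,\psi^2)$, and for $n\neq0$
$$
\alpha(n,s)=L_M(2s+1,\psi_n)\sum_{\substack{(ab)^2\mid n\\(ab,M)=1}}
\mu(a)\psi_n(a)\psi(b)^2a^{-1-2s}b^{-1-4s},
$$
where $\psi_n$ is the primitive character attached to the product of $\psi$ and
the character of $\Q(\sqrt{-n})$. For $n>0$ we have
$\xi(n,y,0)=u\pi\sqrt n\,e^{-2\pi ny}$. For $n\leq0$, $\xi$ vanishes at $s=0$.
In particular $E$ is holomorphic at $s=0$.

\begin{lemma}\label{lem:eis}
Put $\cE=\pi^{-2}L_M(2,\psi^2)\,E(\cdot,0)|W_M$. Then
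$\cE=\sum_{n>0}b_ne(nz)+\cE^-$ with $b_n\in\Zb$. The term $\cE^-$ is zero unless
$\psi$ is quadratic. In that case its Fourier expansion is supported on the
integers $-cx^2$ with $x\in\Q$.
\end{lemma}

\begin{proof}
A term with $n\leq0$ survives only if $\alpha(n,s)$ has a pole at $s=0$. This
gives the statement about $\cE^-$.

Let $n=n_0m^2>0$ with $n_0$ squarefree. The finite sum in $\alpha(n,0)$ becomes
integral on multiplication by $m$, and the omitted Euler factors are integral.
The character $\psi_n$ is odd. Its component at $p$ is quadratic if $p\mid n_0$,
and trivial otherwise. So the functional equation gives
$\pi^{-1}\sqrt{n_0}\,L(1,\psi_n)\sim B_{1,\bar\psi_n}$. This Bernoulli number is
$p$-integral, because the component of $\psi_n$ at $p$ has order less than
$p-1$.
\end{proof}

\subsection{Holomorphic projection}

Let $\mathsf R=2i\,\partial/\partial z+l/y$ be the raising operator in weight
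$l$, and put
$$
P=\pi^{-\nu}\,(\theta|W_M)\cdot\mathsf R^\nu\cE=\sum_nP_n(y)e(nz).
$$
This is a smooth form of weight $k$ on $\Gamma_0(M)$. At each cusp it is a
constant plus $O(y^{-1/2})$. Its holomorphic projection $P_{\rm hol}$ lies in
$M_k(\Gamma_0(M))$, enlarged by $\C E_2$ if $k=2$. It has the same Petersson
products with cusp forms as $P$, and its coefficients for $n\geq1$ are
$$
c_n=\frac{(4\pi n)^{k-1}}{(k-2)!}\,\lim_{s\to0}\int_0^\infty
P_n(y)e^{-4\pi ny}y^{k-2+s}dy;
$$
see \cite[Ch.\,IV, \S\S\,5--6]{GZ} and \cite{IRR}.

Choose a prime $r\nmid Mp$ with $\tr\,\rb(\Fr_r)\neq0$, and with $\psi(r)=-1$ if
$\psi$ is quadratic. Choose another prime $r_0\equiv1\pmod{Mp}$ with
$\tr\,\rb(\Fr_{r_0})\neq2$. The operator $t_0=T_r(T_{r_0}-1-r_0^{k-1})$ is a
unit of $\T_\Q(S)$, and it kills $E_2$ and the Eisenstein series of level $M$.

\begin{lemma}\label{lem:hol}
The cusp form $t_0P_{\rm hol}$ has Fourier coefficients in $\Zb$.
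\end{lemma}

\begin{proof}
Suppose that $r$ divides $n$ exactly once. If $\psi$ is quadratic, then $r$ is
inert in $\Q(\sqrt c)$, so $n$ is not a norm from this field. Thus $\cE^-$ does
not contribute to $P_n$ in any case. By Lemma \ref{lem:eis}, $P_n$ is a
polynomial in $(\pi y)^{-1}$ of degree at most $\nu$ with coefficients in
$\Zb$. The monomial $(\pi y)^{-i}$ contributes $(4n)^i(k-2-i)!/(k-2)!$ to $c_n$.
Hence $c_n\in\Zb$.

It follows that the coefficients of $t_0P_{\rm hol}$ at indices prime to $r$ are
integral. This property is preserved by the $T_l$ with $l\nmid rMp$. By
Chebotarev's theorem, the $\Z_p$-algebra that these operators generate on
$S_k(\Gamma_0(M))$ contains $T_r$, and therefore every $T_{r^i}$. Since
$a(r^in,\phi)=a(n,T_{r^i}\phi)$ for $r\nmid n$, all the coefficients are
integral.
\end{proof}

\subsection{Proof of Prop.\,\ref{prop:trace}}

Let
$$
\phi=\big(\mathrm{Tr}^M_{N_S}((t_0P_{\rm hol})|W_M)\big)\big|W_{N_S}.
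$$
As $p\nmid M$, the $q$-expansion principle \cite{Ka} and Lemma \ref{lem:hol}
show that $\phi$ has coefficients in $\Zb$. So does its $\m_S$-part, which by
Lemma \ref{lem:dep} is
$$
\sum_g\gamma_g\,g^S,\qquad
\gamma_g=\frac{\langle\phi|W,g^S\rangle}{\langle g^S|W,g^S\rangle}
=\frac{\lambda_g(t_0)\,\langle P|W_M,g^S\rangle_M}{u\,\epsilon_S(g)\Lambda^S(g)}.
$$
The coefficients of $g^S$ are real, and
$\mathsf R^\nu y^s=(s+\frac32)\cdots(s+\frac{k-1}2)\,y^{s-\nu}$. Unfolding gives
$$
\langle\theta\,\mathsf R^\nu E(\cdot,s),g^S\rangle_M=
(s+\tfrac32)\cdots(s+\tfrac{k-1}2)\,\frac{\Gamma(s+k/2)}{(4\pi)^{s+k/2}}
\sum_{n\geq1}\frac{\psi(n)\,a(n^2,g^S)}{n^{2s+k}} .
$$
The product of the last series with $L_M(4s+2,\psi^2)$ is
$L^S(2s+1,\Ad g\otimes\psi)$ if $2\in S$. If $2\notin S$ there is an extra
factor $1-\psi(2)^22^{-4s-2}$, which is a unit at $s=0$ by (H1). Since
$\nu+2+k/2=k+1$, we get $\langle P|W_M,g^S\rangle_M=u\,\Lambda^S(g,\psi)$. Now
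apply $t_0^{-1}$ to $\sum\gamma_gg^S$ and take the first Fourier coefficient.
\qed

\bigskip
\section{\bf Galois cohomology and an isolated newform}

We use Ramakrishna's method \cite{Ra,Ta03} to annihilate the Selmer groups of
all the twists $\ad\rb\otimes\psi$ at once. A prime that shrinks one of these
groups may enlarge another that was already zero. We get around this with a pair
of primes, a device related to one of Khare, Larsen and Ramakrishna \cite{KLR}.
Fix $\Sigma$ as in Thm.\,\ref{thm:BK}.

\subsection{Admissible primes}

Write $\kappa_0[G]$ as a product of fields $\kappa_i$. Put
$V_i=\ad\rb\otimes_{\kappa_0}\kappa_i$, where $G_\Q$ acts on $\kappa_i$ through
$G$, and put $V_i^*=\Hom_{\kappa_i}(V_i,\kappa_i)(1)$. Each $\ad\rb\otimes\psi$
is obtained from some $V_i$ by extension of scalars.

Let $F'$ be the compositum of $F(\mu_p)$ and the field cut out by $\rb$. Then
$\Gal(F'/\Q)$ is an extension of $G\times\F_p^\times$ by $\SL_2(\kappa_0)$. It
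contains an element $\sigma_0$ that is trivial on $F$, acts on $\mu_p$ by $2$,
and has $\rb(\sigma_0)=\mathrm{diag}(2^{k/2},2^{k/2-1})$. Call a prime
$q\notin\Sigma$ with $q\nmid6pD_F$ \emph{admissible} if some Frobenius element
at $q$, which we then fix, restricts to $\sigma_0$. Such a prime splits in $F$.

The eigenvalues of $\sigma_0$ are $\frac12,1,2$ on $V_i$, and $1,2,4$ on
$V_i^*$. Let $V$ be one of these modules, and let $V^{(a)}$ denote its
eigenlines. For admissible $q$,
$$
H^1(\Q_q,V)=H^1(\Q_q,V^{(1)})\oplus H^1(\Q_q,V^{(2)}),
$$
and both summands are lines. The first consists of the unramified classes. A
fixed basis of $V^{(1)}$ and evaluation at Frobenius give a coordinate $\ur_q$
on it. Local duality pairs the first line for $V_i$ with the second for $V_i^*$,
and conversely. So we can choose coordinates $\ram_q$ on the second lines such
that
\begin{equation}\label{eq:tate}
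\langle c,c'\rangle_q=\ur_q(c)\,\ram_q(c')+\ram_q(c)\,\ur_q(c').
\end{equation}

\begin{lemma}\label{lem:cheb}
For each $i$, take finitely many $\kappa_i$-linearly independent classes in
$H^1(\Q,V_i)$, and likewise in $H^1(\Q,V_i^*)$. There are infinitely many
admissible $q$ at which all these classes are unramified and have any prescribed
values of $\ur_q$.
\end{lemma}

\begin{proof}
The $\F_p[\SL_2(\kappa_0)]$-module $\ad\rb$ is simple, with endomorphism field
$\kappa_0$. Its multiplicity spaces in the $V_i$ and the $V_i^*$ are pairwise
non-isomorphic simple $\kappa_0[G\times\F_p^\times]$-modules. So the $V_i$ and
$V_i^*$ are pairwise non-isomorphic simple $\F_p[G_\Q]$-modules, with
endomorphism fields $\kappa_i$. For each of them $H^1(F'/\Q,V)=0$, because
$p\nmid d$ and $H^1(\SL_2(\kappa_0),\ad\rb)=0$ for $p\geq7$
\cite[Lemma 2.48]{DDT}. Hence the classes restrict to independent equivariant
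homomorphisms on $G_{F'}$. Together these map $G_{F'}$ onto the sum of their
targets. So some lift of $\sigma_0$ to $G_\Q$ gives the prescribed values, and
Chebotarev's theorem applies.
\end{proof}

\subsection{Annihilating the Selmer groups}

For a finite set $Q$ of admissible primes, let $\cL(Q)$ be the following local
conditions on $V_i$. At $p$ take the Fontaine--Laffaille subspace, at
$\Sigma_0$ take all classes, at $q\in Q$ impose $\ur_q=0$, and elsewhere take
the unramified classes. The dimension of the local condition exceeds that of the
local $H^0$ by $1$ at $p$ and by $-1$ at infinity. At all other places the two
agree; at $\Sigma_0$ this is (H3). The Greenberg--Wiles formula therefore gives
$$
\dim H^1_{\cL(Q)}(\Q,V_i)=\dim H^1_{\cL(Q)^\perp}(\Q,V_i^*)=:n_i(Q).
$$

\begin{proposition}\label{prop:kill}
There is a set $Q$ such that $n_i(Q)=0$ for all $i$.
\end{proposition}

\begin{proof}
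Adding one prime $q$ changes $n_i$ by at most $1$. We claim:
\begin{itemize}
\item[$(*)$] if $\ur_q$ is nonzero on the Selmer group and on the dual Selmer
group, then $n_i$ drops by $1$.
\end{itemize}
Indeed, by global reciprocity and (\ref{eq:tate}), a class that satisfies the
conditions away from $q$ is then unramified at $q$. So the new Selmer group is
the kernel of $\ur_q$ on the old one. By $(*)$ and Lemma \ref{lem:cheb} we reach
a set $Q_1$ with $n_i(Q_1)\leq1$ for all $i$. Let $I_0$ and $I_1$ be the sets of
$i$ with $n_i(Q_1)=0$ and $n_i(Q_1)=1$.

Let $i\in I_0$, and let $q\notin Q_1$ be admissible. Dropping the condition at
$q$ makes both Selmer groups one-dimensional. They are spanned by classes
$c_{i,q}\in H^1(\Q,V_i)$ and $c'_{i,q}\in H^1(\Q,V_i^*)$ with $\ram_q=1$. Put
$x_i(q)=\ur_q(c_{i,q})$. We have no control over this number.

For $i\in I_1$, let $c_i$ and $c_i'$ span the Selmer group and the dual Selmer
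group. Put $X=\prod_{i\in I_0}\kappa_i$. Choose distinct admissible primes
$q_x$, one for each $x\in X$, with $\ur_{q_x}(c_i)=1$ and $\ur_{q_x}(c_i')=0$
for all $i\in I_1$. As $c_i'$ is locally trivial at $q_x$, dropping the
condition at $q_x$ gives a two-dimensional Selmer group. It maps isomorphically
onto $H^1(\Q_{q_x},V_i)$. Hence $n_i(Q_1\cup\{q_x\})=1$. The new Selmer group is
spanned by a class $c_{i,x}$ ramified at $q_x$, and the dual group is still
spanned by $c_i'$.

Now choose an admissible prime $r$ such that, for all $x=(x_i)\in X$,
\begin{align*}
\ur_r(c_{i,x})&=1, & \ur_r(c_i')&=1 && (i\in I_1),\\
\ur_r(c_{i,q_x})&=1, & \ur_r(c'_{i,q_x})&=1-x_i\cdot x_i(q_x) && (i\in I_0).
\end{align*}
Lemma \ref{lem:cheb} applies, since the classes attached to different $x$ are
ramified at different primes. Only now do we choose $x$. Take
$x=(x_i(r))_{i\in I_0}$, $q=q_x$ and $Q=Q_1\cup\{q,r\}$.

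For $i\in I_1$ we get $n_i(Q)=0$ from $(*)$. For $i\in I_0$, the Selmer group is
the kernel of $(\ur_q,\ur_r)$ on the span of $c_{i,q}$ and $c_{i,r}$.
Reciprocity for $c_{i,r}$ and $c'_{i,q}$ gives
$\ur_q(c_{i,r})=-\ur_r(c'_{i,q})$. So this map has determinant
$$
x_i(q)\,x_i(r)+\ur_r(c'_{i,q})\,\ur_r(c_{i,q})=1. \qedhere
$$
\end{proof}

\subsection{The auxiliary newform}

Fix $Q$ as in Prop.\,\ref{prop:kill}, and put $S_0=\Sigma_0\cup Q$.

\begin{lemma}\label{lem:f0}
Exactly one $f_0\in\cF_\Q(S_0)$ is ramified at every prime of $Q$. No member of
$\cF_\Q(S_0)$ has conductor divisible by $q^2$ with $q\in Q$.
\end{lemma}

\begin{proof}
Let $q\in Q$, so that $q\not\equiv\pm1\pmod p$. Every lift of
$\rb|_{G_{\Q_q}}$ has a basis in which Frobenius is diagonal and inertia is upper
triangular and unipotent. This gives the second assertion. Call a lift
\emph{special} if the ratio of the two diagonal entries of Frobenius is $q$.
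Ramified lifts in characteristic zero are special. Being special is a formally
smooth condition, with tangent space $\ur_q=0$ \cite{Ra,Ta03}.

Consider the deformations of $\rb$ with determinant $\det\rho_f$ that are
Fontaine--Laffaille at $p$, special at $Q$, and unramified outside
$S_0\cup\{p\}$. All the local conditions are formally smooth, those at
$\Sigma_0$ by (H3). The Selmer group and the dual Selmer group vanish, so the
universal deformation ring is $\cO$ ({\it loc.\,cit.}). This proves uniqueness.
By Thm.\,\ref{thm:DFG}(c), the universal deformation comes from some
$f_0\in\cF_\Q(S_0)$. If $f_0$ were unramified at some $q\in Q$, its Satake
parameters would have ratio $q$, contrary to Deligne's bound.
\end{proof}

\begin{lemma}\label{lem:self0}
$\ssl_F(S_0,f_0)=d\cdot\ssl_\Q(S_0,f_0)$.
\end{lemma}

\begin{proof}
Let $A=A_{f_0}\otimes\psi$ and $A_n=A[\varpi^n]$. As $\psi$ is trivial on
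$G_{\Q_q}$ for $q\in Q$, it suffices to prove that
$$
\Sel_{S_0}(\Q,A)\ \longrightarrow\ \bigoplus_{q\in Q}H^1(\Q_q,A)
$$
is an isomorphism. We have $H^1(\Q,A_n)=H^1(\Q,A)[\varpi^n]$. Give $A_n$ the
local conditions that define the kernel of this map. At $q\in Q$ the condition
is the kernel of $H^1(\Q_q,A_n)\to H^1(\Q_q,A)$, which is
$H^0(\Q_q,A)/\varpi^n$.

In the basis used above, $H^0(\Q_q,A)$ consists of diagonal matrices. It is
finite because $f_0$ ramifies at $q$. So the condition at $q$ has the same order
as $H^0(\Q_q,A_n)$. For $n=1$ it is spanned by a cocycle
$\sigma\mapsto\sigma y-y$ with $y$ diagonal. This cocycle has strictly upper
triangular values, so the condition is $\ur_q=0$.

By Prop.\,\ref{prop:kill}, the Selmer group of $A_1$ vanishes. Hence so does
that of every $A_n$, and the map is injective. The Greenberg--Wiles formula now
shows that the dual Selmer group of $A_n$ vanishes too. By Poitou--Tate duality
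the map is surjective on $\varpi^n$-torsion for every $n$.
\end{proof}

\begin{proposition}\label{prop:B}
For every $S\supset S_0$ we have $\ssl_F(S,f_0)\leq\sa_F(S,f_0)<\infty$.
\end{proposition}

\begin{proof}
Fix $\psi\neq1$. For $g\in\cF_\Q(S_0)$ put
$$
\beta(g)=\frac{\Lambda^{S_0}(g,\psi)}{\epsilon_{\Sigma_0}(g)\,\Lambda^{S_0}(g)}.
$$
Let $Q'\subset Q$ and $g\in\cF_\Q(\Sigma_0\cup Q')$. Since $\psi(q)=1$ for
$q\in Q$, we may replace $S_0$ by $\Sigma_0\cup Q'$ in this quotient without
changing it. By Lemma \ref{lem:f0}, $\epsilon_q(g)=q^{-1}$ for $q\in Q'$,
whatever $g$ is. So Prop.\,\ref{prop:trace} says that the sum of $\beta(g)$ over
$\cF_\Q(\Sigma_0\cup Q')$ is integral. Inclusion and exclusion, with
Lemma \ref{lem:f0}, give
$$
\beta(f_0)=\sum_{Q'\subset Q}(-1)^{|Q\setminus Q'|}
\sum_{g\in\cF_\Q(\Sigma_0\cup Q')}\beta(g)\ \in\ \Zb .
$$
Thus $v(\Lambda^{S_0}(f_0,\psi))\geq v(\Lambda^{S_0}(f_0))$ for all $\psi$. By
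(\ref{eq:factor}), Thm.\,\ref{thm:DFG}(b) and Lemma \ref{lem:self0},
$$
\sa_F(S_0,f_0)\ \geq\ d\cdot\sa_\Q(S_0,f_0)\ =\ d\cdot\ssl_\Q(S_0,f_0)
\ =\ \ssl_F(S_0,f_0).
$$
Lemma \ref{lem:change} passes from $S_0$ to $S$.
\end{proof}

\bigskip
\section{\bf Congruence ideals and the main theorems}

\subsection{The numerical criterion}\label{sec:alg}

Let $\T=\T_F(S)$ and $g\in\cF_F(S)$. The elements of $\T$ that are killed by
every $\lambda_{g'}$ with $g'\neq g$ form a saturated submodule $\cO t_g$ of
rank one. The congruence ideal of $g$ is generated by $\lambda_g(t_g)$. Put
$\se(S,g)=v(\lambda_g(t_g))$.

\begin{lemma}\label{lem:gen}
Let $h=\sum J(g)\lambda_g\in\Hom_\cO(\T,\cO)$. Then $-v(J(g))\leq\se(S,g)$ for
all $g$. If $\T$ is Gorenstein and equality holds for one $g$, then it holds for
all $g$.
\end{lemma}

\begin{proof}
The inequality says that $h(t_g)=J(g)\lambda_g(t_g)$ is integral. Equality says
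that it is a unit. If $\T$ is Gorenstein, then $\Hom_\cO(\T,\cO)$ has a
generator $h_0$ over $\T$. Since $t_g$ is primitive, some linear form is a unit
on it, and so $h_0(t_g)$ is a unit. Write $h=th_0$. Then
$h(t_g)=\lambda_g(t)h_0(t_g)$. This is a unit exactly when $t$ is a unit of the
local ring $\T$.
\end{proof}

Let $R=R_F(S)$ be the universal ring for deformations of $\rb|_{G_F}$ with
determinant $\det\rho_f$ that are Fontaine--Laffaille above $p$ and unramified
outside $S\cup\{p\}$. It is generated by traces, and the $\rho_g$ give a
surjection $R\to\T$. Let $g\in\cF_\Q(S)$, and let $\p\subset R$ be the kernel of
$\lambda_{g_F}$. Then $\p/\p^2$ is dual to $\Sel_S(F,A_g)$. The criterion of
Wiles and Lenstra \cite[Thm.\,5.3]{DDT} states that
\begin{equation}\label{eq:wiles}
\se(S,g_F)\ \leq\ \ssl_F(S,g),
\end{equation}
with equality if and only if $R\to\T$ is an isomorphism of complete
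intersections.

\subsection{The main theorem on Selmer groups}\label{sec:proof1}

\begin{proof}[\bf Proof of Thm.\,\ref{thm:BK}]
Let $S=\Sigma\cup Q$, so that $f$ and $f_0$ both lie in $\cF_\Q(S)$. Take an even
character and an odd character from Prop.\,\ref{prop:nv}, and let $\chi_\pm$ be
their composites with the norm from $F$. The $L$-function of $g_F\otimes\chi_\pm$
factors over $\Psi$. So for $g\in\cF_\Q(S)$ we have
\begin{equation}\label{eq:unit}
L(1,g_F^S\otimes\chi_\pm)\ \sim\ \pi^d\,\Omega^\pm(g)^d .
\end{equation}
The linear form of Prop.\,\ref{prop:h} therefore has $-v(J(g_F))=\sa_F(S,g)$.
By Lemma \ref{lem:gen}, (\ref{eq:wiles}) and Prop.\,\ref{prop:B},
$$
\sa_F(S,f_0)\ \leq\ \se(S,f_{0,F})\ \leq\ \ssl_F(S,f_0)\ \leq\ \sa_F(S,f_0).
$$
All three inequalities are thus equalities. By the second, $R\simeq\T$ is a
complete intersection, and in particular Gorenstein. By the first and
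Lemma \ref{lem:gen}, $\sa_F(S,f)=\se(S,f_F)$. The numerical criterion at $f_F$
gives $\se(S,f_F)=\ssl_F(S,f)$. So the subgroup $\Sel_\Sigma(F,A_f)$ is finite,
and Lemma \ref{lem:change} gives $\ssl_F(\Sigma,f)=\sa_F(\Sigma,f)$. By
(\ref{eq:factor}) this is the first assertion.

Suppose now that $\rb$ ramifies at every prime dividing $N$, and take
$\Sigma=\Sigma_0$. Let $w\mid N$. By (H3), Frobenius does not have the eigenvalue
$1$ modulo $\varpi$ on the inertia invariants of $\ad\rho_f(1)$. So
$L_w(1,\Ad f_F)$ is a unit. By (H3) and local duality, $H^2(F_w,\ad\rho_f)=0$,
and hence $H^1_f(F_w,A_f)=H^1(F_w,A_f)$. This proves the second assertion.
\end{proof}

\subsection{The main theorem on periods and congruences}\label{sec:proof2}

\begin{proof}[\bf Proof of Thm.\,\ref{thm:DHI}]
Take $\Sigma=\Sigma_0$. Let $H$ be the module of \S\,\ref{sec:coh} for the
newform $\phi=f_F$. Put $\delta^\pm=\omega^\pm(f_F)/\Omega^\pm(f_F)$ and
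$b^\pm=v(\Omega^\pm(f)^d/\Omega^\pm(f_F))$. The number
$\ell_{\chi_\pm}(\delta^\pm)$ is integral, and removing Euler factors keeps it
so. Thus (\ref{eq:symbol}) and (\ref{eq:unit}) give $b^\pm\geq0$.

By the Rankin--Selberg formula, $\langle f_F,f_F\rangle$ is a unit times
$\Lambda^\Sigma(f_F)$ times some of the factors $L_w(1,\Ad f_F)$ with $w\mid N$.
We have just seen that these factors are units. Since $f_F|W=\pm f_F$,
(\ref{eq:cup}) gives
$$
v([\delta^+,\delta^-])=\sa_F(\Sigma,f)+b^++b^- .
$$
The discriminant $[\delta^+,\delta^-]$ divides the congruence number, as in
\cite{Hi81} and \cite[\S\,4.1]{BR}. To see this, choose $y\in H$ of sign $-$ with
$[\delta^+,y]=1$, and let $t=t_{f_F}\in\T_F(\Sigma)$. Then $ty\in\cO\delta^-$
and $[\delta^+,ty]=\lambda_{f_F}(t)$. Using (\ref{eq:wiles}) and
Thm.\,\ref{thm:BK}, we obtain
$$
\sa_F(\Sigma,f)+b^++b^-\ \leq\ \se(\Sigma,f_F)\ \leq\ \ssl_F(\Sigma,f)
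\ =\ \sa_F(\Sigma,f).
$$
So $b^+=b^-=0$, which is (1). It also follows that
$R_F(\Sigma)\simeq\T_F(\Sigma)$.

By Thm.\,\ref{thm:BK} for $F$ and for $\Q$, the number in (2) has valuation
$\sum_{\psi\neq1}\len\,\Sel_\Sigma(\Q,A_f\otimes\psi)$. This is positive exactly
when $G$ acts nontrivially on $\Sel_\Sigma(F,A_f)[\varpi]$, which is the tangent
space of $R_F(\Sigma)/\varpi$. As $p\nmid d$, this happens exactly when $G$ acts
nontrivially on $R_F(\Sigma)\simeq\T_F(\Sigma)$. That ring is reduced and flat
over $\cO$. So the action is nontrivial exactly when $G$ moves some member of
$\cF_F(\Sigma)$. The last sentence of (2) is cyclic descent.
\end{proof}

\bigskip
\section{\bf Simultaneous non-vanishing modulo $p$}\label{sec:nv}

It remains to prove Prop.\,\ref{prop:nv}. For the twists of a single form,
non-vanishing modulo $p$ is studied in \cite{AS}, \cite{LS} and, recently,
\cite{CD}. We need one character that serves several forms. The Galois averaging
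in \S\,\ref{sec:avg} is that of Washington \cite{Wa} and Sinnott \cite{Si}. The
use of powers of $3$ congruent to $1$ in Lemma \ref{lem:key} is modelled on
Serre's use of units in \cite{Se}.

\subsection{Modular symbols modulo $p$}

Let $g\in\cF_\Q(S)$ and $\psi\in\Psi$. Let $S'$ consist of $S$, the prime $3$,
and the primes dividing the conductor of $\psi$. Put
$g_\psi=\sum_n\psi(n)a(n,g^{S'})e(nz)$. This is a form on $\Gamma_1(L_1)$ for
some $L_1$ prime to $p$. Put $L=pL_1$. For $x\in\mathbb P^1(\Q)$ consider
$$
\frac1{\Omega^\varepsilon(g)}\Big(\int_x^{i\infty}g_\psi(z)\,dz
+\varepsilon\int_{-x}^{i\infty}g_\psi(z)\,dz\Big).
$$
This is the value, on the constant polynomial $1$, of the $\varepsilon$-part of
the modular symbol of $g_\psi/\Omega^\varepsilon(g)$.

Each of $g_\psi$ and $g^{S'}$ is obtained from the other by multiplying the
coefficients by an even integral function with period prime to $p$. So each is
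an integral combination of translates of the other by $p$-integral rational
numbers. By Thm.\,\ref{thm:DFG}(a), this modular symbol is therefore integral,
and it is nonzero modulo $\varpi$. Let $\Phi(x)$ be the reduction of the
displayed number. It has the following properties.
\begin{itemize}
\item[(P1)] $\Phi(\gamma x)=\Phi(x)+\Phi(\gamma\infty)$ for
$\gamma\in\Gamma_1(L)$, and $\Phi(\infty)=0$.
\item[(P2)] $\Phi(-x)=\varepsilon\Phi(x)$, and
$\Phi(x)+\Phi(x+\frac13)+\Phi(x+\frac23)=0$.
\item[(P3)] $\tr\,\rb(\Fr_r)\,\Phi(x)=\Phi(rx)+\sum_{j\bmod r}\Phi(\frac{x+j}r)$
for primes $r\equiv1\pmod L$.
\item[(P4)] $\Phi$ is not identically zero.
\end{itemize}
Indeed, (P1) holds because $\Gamma_1(p)$ fixes the polynomial $1$ modulo $p$.
Property (P2) holds because $3\in S'$, and (P3) is the Hecke relation. Property
(P4) holds because the translates of $1$ under $\Gamma_1(L_1)$ span the
polynomials of degree at most $k-2$ modulo $p$.

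Let $\chi$ have conductor $3^n$ with $n$ large, and let $\chi(-1)=\varepsilon$.
By Birch's formula,
\begin{equation}\label{eq:birch}
L(1,g^S\otimes\bar\chi\psi)\sim\pi\,\Omega^\varepsilon(g)
\quad\Longleftrightarrow\quad
\sum_{a\bmod3^n}\chi(a)\Phi(a/3^n)\neq0 .
\end{equation}

Fix a finite field $\kappa$ that contains the cube roots of unity and the values
of the finitely many functions $\Phi$. Let $3^m$ be the exact power of $3$
dividing $|\kappa^\times|$. For a $3^m$-th root of unity $\zeta\in\kappa$, put
$$
\Phi_\zeta(x)=\sum_{j\bmod3^m}\zeta^j\,\Phi(x+j/3^m).
$$
Then $\Phi_\zeta(x+3^{-m})=\zeta^{-1}\Phi_\zeta(x)$. Moreover $\Phi_\zeta$
satisfies (P1) and (P3) with $L$ replaced by $L'=9^mL$. For (P1), note that
translation by $j/3^m$ conjugates $\Gamma_1(L')$ into $\Gamma_1(L)$. Write
$L'=3^eL_0$ with $3\nmid L_0$.

\subsection{A vanishing criterion}

\begin{lemma}\label{lem:key}
Let $\zeta$ have order $3^m$, and let $b_0$ be prime to $3$. Let $\cN$ be the
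set of $n$ such that $\Phi_\zeta(b/3^n)=0$ for all $b\equiv b_0\pmod{3^m}$.
Suppose that $\cN$ contains $n=2t-m$ with $t\geq e+m$. Suppose also that for
every $D\geq1$ it contains $n+s$ for some positive multiple $s$ of $D$. Then
$\Phi_\zeta=0$.
\end{lemma}

\begin{proof}
We let a nonzero vector $(x_1,x_2)\in\Z^2$ stand for the cusp $x_1/x_2$. Let
$\mathbf x\equiv(1,0)\pmod{L'}$ be primitive, and let
$\mathbf y\equiv(b_0,0)\pmod{3^m}$. We claim that
\begin{equation}\label{eq:edge}
\det(\mathbf x,\mathbf y)=3^{n'}\text{ with }n'\in\cN
\quad\Longrightarrow\quad\Phi_\zeta(\mathbf x)=\Phi_\zeta(\mathbf y).
\end{equation}
Indeed, $\mathbf x$ is the first column of some $\gamma\in\Gamma_1(L')$. Then
$\gamma^{-1}\mathbf y=(b,3^{n'})$ with $b\equiv b_0\pmod{3^m}$, and (P1) applies.

Now let $\mathbf x=(a,3^tc)$ be primitive, with $a\equiv1\pmod{L'}$, $L_0\mid c$
and $3\nmid c$. Choose an integer $z$ with
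$$
az\equiv3^{t-m}\pmod c,\qquad az\equiv b_0c\pmod{3^m}.
$$
Then $3\nmid cz$. So there is $s>0$ with $3^s\equiv1\pmod{cz}$ and $n+s\in\cN$.
The integer $Y=(1-3^s)/cz$ is prime to $3$. Put
$$
\mathbf x'=(a+3^{t-m}cY,\ 3^tc),\qquad
\mathbf y=\Big(\frac{az-3^{s+t-m}}c,\ 3^tz\Big).
$$
The vector $\mathbf x'$ is primitive and congruent to $(1,0)$ modulo $L'$. The
vector $\mathbf y$ is integral and congruent to $(b_0,0)$ modulo $3^m$. Also
$$
\det(\mathbf x,\mathbf y)=3^{n+s},\qquad
\det(\mathbf x',\mathbf y)=3^{n+s}+3^ncYz=3^n .
$$
By (\ref{eq:edge}), $\Phi_\zeta(\mathbf x)=\Phi_\zeta(\mathbf x')$. But the cusp
$\mathbf x'$ is the cusp $\mathbf x$ translated by $Y/3^m$. So
$\Phi_\zeta(\mathbf x')=\zeta^{-Y}\Phi_\zeta(\mathbf x)$, and therefore
$\Phi_\zeta(\mathbf x)=0$.

Put $L''=3^{t+1}L_0$. We have shown that $\Phi_\zeta$ vanishes on the
$\Gamma(L'')$-orbit of $(1,3^tL_0)$. By (P1), $\Phi_\zeta(\gamma\infty)=0$ for
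all $\gamma\in\Gamma(L'')$, and so $\Phi_\zeta$ is $\Gamma(L'')$-invariant.
Choose a prime $r\equiv1\pmod{L''}$ with $\tr\,\rb(\Fr_r)\neq2$. In (P3) take
the representatives $j$ to be divisible by $L''$. Then the $r+1$ cusps on the
right are all $\Gamma(L'')$-equivalent to $x$. Hence
$\tr\,\rb(\Fr_r)\,\Phi_\zeta=2\Phi_\zeta$, and $\Phi_\zeta=0$.
\end{proof}

\subsection{Proof of Prop.\,\ref{prop:nv}}\label{sec:avg}

For each large $n\equiv m\pmod2$, choose $\chi_n$ of conductor $3^n$ with
$\chi_n(-1)=\varepsilon$. We identify it with its reduction. Then
$\zeta_n=\chi_n(1+3^{n-m})$ has order $3^m$. Suppose that the proposition fails.
Then for each large $n$ the sum in (\ref{eq:birch}) vanishes for $\chi_n$ and
one of the functions $\Phi$. Colour $n$ by the pair $(\Phi,\zeta_n)$. There are
finitely many colours.

The trace of $\chi_n(a)$ from $\kappa(\chi_n)$ to $\kappa$ is zero unless
$a\equiv\pm1\pmod{3^{n-m}}$. In that case it is $3^{n-1-m}\chi_n(a)$. Let $b$ be
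prime to $3$. Multiply the vanishing sum by $\chi_n(b)^{-1}$, take the trace,
and use (P2). This gives
$$
\sum_{j\bmod3^m}\zeta_n^j\,\Phi\Big(\frac b{3^n}+\frac{bj}{3^m}\Big)=0 .
$$
In other words, $\Phi_\zeta(b/3^n)=0$ whenever $\zeta^b=\zeta_n$.

There are arbitrarily large $n$ with the following property: for every $D$,
some $n'>n$ with $n'\equiv n\pmod D$ has the same colour as $n$. Otherwise each
large $n$ would have a modulus $D_n$ for which this fails. A sequence
$n_1<n_2<\cdots$ with $n_{i+1}\equiv n_i\pmod{2D_{n_1}\cdots D_{n_i}}$ would
then have pairwise distinct colours.

Take such an $n$, of colour $(\Phi,\zeta_n)$. For each $\zeta$ of order $3^m$,
choose $b_0$ with $\zeta^{b_0}=\zeta_n$. Lemma \ref{lem:key} gives
$\Phi_\zeta=0$. For $\zeta$ of smaller order, $\Phi_\zeta=0$ by (P2). Hence
$3^m\Phi=\sum_\zeta\Phi_\zeta=0$, which contradicts (P4). \qed

\begin{thebibliography}{99}

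\bibitem{AS} A. Ash and G. Stevens, {\it Modular forms in characteristic $\ell$
and special values of their $L$-functions}, Duke Math. J. 53 (1986).

\bibitem{BR} B. Balasubramanyam and A. Raghuram, {\it Special values of adjoint
$L$-functions and congruences for automorphic forms on $\GL(n)$ over a number
field}, Amer. J. Math. 139 (2017).

\bibitem{Br} C. Breuil, {\it Une remarque sur les repr\'esentations locales
$p$-adiques et les congruences entre formes modulaires de Hilbert}, Bull. Soc.
Math. France 127 (1999).

\bibitem{Ca} H. Carayol, {\it Sur les repr\'esentations $\ell$-adiques
associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19
(1986).

\bibitem{CD} {\it Cusp distribution and $\ell$-divisibility of cyclotomic
$L$-values}, preprint, arXiv:2612.21606.

\bibitem{DDT} H. Darmon, F. Diamond and R. Taylor, {\it Fermat's last theorem},
in Elliptic curves, modular forms and Fermat's last theorem, Int. Press, 1997.

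\bibitem{DFG} F. Diamond, M. Flach and L. Guo, {\it The Tamagawa number
conjecture of adjoint motives of modular forms}, Ann. Sci. \'Ecole Norm. Sup. 37
(2004); longer version, arXiv:2512.02348.

\bibitem{Di05} M. Dimitrov, {\it Galois representations modulo $p$ and
cohomology of Hilbert modular varieties}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem{Di13} M. Dimitrov, {\it Automorphic symbols, $p$-adic $L$-functions and
ordinary cohomology of Hilbert modular varieties}, Amer. J. Math. 135 (2013).

\bibitem{DHI} K. Doi, H. Hida and H. Ishii, {\it Discriminant of Hecke fields
and twisted adjoint $L$-values for $\GL(2)$}, Invent. Math. 134 (1998).

\bibitem{Gh} E. Ghate, {\it Adjoint $L$-values and primes of congruence for
Hilbert modular forms}, Compositio Math. 132 (2002).

\bibitem{GZ} B. Gross and D. Zagier, {\it Heegner points and derivatives of
$L$-series}, Invent. Math. 84 (1986).

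\bibitem{Hi81} H. Hida, {\it Congruences of cusp forms and special values of
their zeta functions}, Invent. Math. 63 (1981).

\bibitem{Hi90} H. Hida, {\it $p$-adic $L$-functions for base change lifts of
$\GL_2$ to $\GL_3$}, in Automorphic forms, Shimura varieties, and $L$-functions
II, Academic Press, 1990.

\bibitem{Hi94} H. Hida, {\it On the critical values of $L$-functions of $\GL(2)$
and $\GL(2)\times\GL(2)$}, Duke Math. J. 74 (1994).

\bibitem{Hi99} H. Hida, {\it Non-critical values of adjoint $L$-functions for
$\SL(2)$}, Proc. Sympos. Pure Math. 66.1 (1999).

\bibitem{IRR} \"O. Imamo\u glu, M. Raum and O. Richter, {\it Holomorphic
projections and Ramanujan's mock theta functions}, Proc. Natl. Acad. Sci. USA
111 (2014).

\bibitem{Ka} N. Katz, {\it $p$-adic properties of modular schemes and modular
forms}, Lecture Notes in Math. 350, Springer, 1973.

\bibitem{Kh} C. Khare, {\it On isomorphisms between deformation rings and Hecke
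rings}, Invent. Math. 154 (2003).

\bibitem{KLR} C. Khare, M. Larsen and R. Ramakrishna, {\it Constructing
semisimple $p$-adic Galois representations with prescribed properties}, Amer. J.
Math. 127 (2005).

\bibitem{Ki} M. Kisin, {\it Potentially semi-stable deformation rings}, J. Amer.
Math. Soc. 21 (2008).

\bibitem{LS} J. Lee and H.-S. Sun, {\it Dynamics of continued fractions and
distribution of modular symbols}, arXiv:1902.06277.

\bibitem{LZ} D. Loeffler and S. L. Zerbes, {\it Iwasawa theory for the symmetric
square of a modular form}, J. Reine Angew. Math. 752 (2019).

\bibitem{LX} Q. Lv and B. Xie, {\it Comparison of canonical periods under base
change}, arXiv:2512.08599.

\bibitem{Ra} R. Ramakrishna, {\it Deforming Galois representations and the
conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002).

\bibitem{Se} J.-P. Serre, {\it Le probl\`eme des groupes de congruence pour
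$\SL_2$}, Ann. of Math. 92 (1970).

\bibitem{Sh75} G. Shimura, {\it On the holomorphy of certain Dirichlet series},
Proc. London Math. Soc. 31 (1975).

\bibitem{Sh78} G. Shimura, {\it The special values of the zeta functions
associated with Hilbert modular forms}, Duke Math. J. 45 (1978).

\bibitem{Si} W. Sinnott, {\it On a theorem of L. Washington}, Ast\'erisque
147--148 (1987).

\bibitem{St} J. Sturm, {\it Special values of zeta functions, and Eisenstein
series of half integral weight}, Amer. J. Math. 102 (1980).

\bibitem{Ta89} R. Taylor, {\it On Galois representations associated to Hilbert
modular forms}, Invent. Math. 98 (1989).

\bibitem{Ta03} R. Taylor, {\it On icosahedral Artin representations, II}, Amer.
J. Math. 125 (2003).

\bibitem{TU} J. Tilouine and E. Urban, {\it Integral period relations and
congruences}, Algebra Number Theory 16 (2022), 647--695.

\bibitem{Wa} L. Washington, {\it The non-$p$-part of the class number in a
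cyclotomic $\Z_p$-extension}, Invent. Math. 49 (1978).

\end{thebibliography}
\end{document}
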